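\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bd}{\mathbf d}
\newcommand{\bh}{\mathbf h}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Breather and bubble resolution for the Szeg\H{o} equation]{Breather and bubble resolution\\ for the cubic Szeg\H{o} flow on the line\\ with arbitrary Lax multiplicities}
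\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the long--time behaviour of every $H^{1/2}$ solution of the cubic Szeg\H{o} equation on the line, with no assumption on the Lax spectrum. The solution splits into traveling quasi--periodic breathers and rational bubbles. The bubbles are produced by the multiple eigenvalues, and they shrink to points at the rate $|t|^{-2+o(1)}$. The result extends to all square integrable data with a compact Hankel operator. For smooth decaying data, each bubble is an explicit breather compressed by the exact factor $t^2$, and the convergence is also uniform. Two examples show that this exact law may fail in $H^{1/2}$, and that the resolution itself fails for a datum belonging to $H^s$ for all $s<1/2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Long--time dynamics and multiple Lax spectrum}
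G\'erard and Grellier \cite{GG10} proposed the cubic Szeg\H{o} equation on the circle as an integrable Hamiltonian system without dispersion. The equation on the line was first studied by Pocovnicu \cite{Poc11a}, \cite{Poc11b}, who classified its solitons and obtained soliton resolution for generic rational data. She also treated rational data of degree two whose Lax operator has a double eigenvalue. In that case the solution is one soliton plus a remainder which is not small in $H^{1/2}$, one pole approaches the real axis, and the $H^s$ norm can be bounded below by a multiple of $|t|^{2s-1}$ for $s>1/2$. G\'erard and Pushnitski solved the inverse spectral problem for rational functions with arbitrary multiplicities, and deduced that $H^1$ trajectories are generically unbounded \cite{GP22}. In \cite{GP24} they found an explicit formula for the flow and extended it to square integrable data.

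Formulae of this type have led to resolution theorems for the half--wave maps equation \cite{GL25}, \cite{TT26} and for the Benjamin--Ono equation \cite{GaGM26}, \cite{GaG26}. For the Szeg\H{o} equation, the most general result we know is due to G\'erard and Grellier \cite[Theorem 1.2]{GG26}: if the datum is in $H^{1/2}$ and all positive eigenvalues of the Lax operator are simple, then the solution is asymptotic in $H^{1/2}$ to a sum of traveling quasi--periodic breathers.

In this paper we remove the spectral assumption. The conclusion has to change, because a resolution into traveling breathers turns out to hold in $H^{1/2}$ \emph{only} when the spectrum is simple. An eigenvalue of multiplicity $m$ contributes one pole to a traveling breather, and $m-1$ poles which converge to the real axis. We determine the position and the scale of these poles, and we obtain a remainder which is small in $H^{1/2}$.

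\subsection{The setting}
We write $\hat f(\xi)=\int_\R f(x)\mathrm e^{-ix\xi}dx$. The Hardy space $L^2_+$ consists of the $f\in L^2(\R)$ with $\hat f$ supported in $[0,\infty)$; its elements are identified with holomorphic functions on $\C_+$. The orthogonal projector onto $L^2_+$ is $\Pi$, inner products are linear in the first argument, and $H^s_+=H^s\cap L^2_+$. The equation is
\begin{equation}\label{Szego}
i\partial_tu=\Pi(|u|^2u),\qquad u(0)=u_0 .
\end{equation}
It is globally wellposed in $H^s_+$ for $s\ge\frac12$ \cite{Poc11a}, and its flow extends continuously to $L^2_+$ \cite{GP24}. The Lax operator is the antilinear Hankel operator $H_uf=\Pi(u\bar f)$, whose square is linear, self--adjoint and nonnegative.

For $1\le p\le\infty$, let $\fS_p$ be the Schatten class, $\fS_\infty$ being the compact operators, and set
\[
\cX_p=\{u\in L^2_+:\ H_u\in\fS_p\},\qquad \|u\|_{\cX_p}=\|u\|_{L^2}+\|H_u\|_{\fS_p}.
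\]
Since
\begin{equation}\label{HS}
2\pi\|H_u\|_{\fS_2}^2=\|u\|_{\dot H^{1/2}}^2:=\frac1{2\pi}\int_0^\infty\xi|\hat u(\xi)|^2d\xi,
\end{equation}
we have $\cX_2=H^{1/2}_+$ with equivalent norms. The largest of these spaces is $\cX_\infty=L^2_+\cap VMO$, and the smallest one, $\cX_1$, embeds into $L^\infty$; see \cite{Pel03} and Lemma \ref{vertical} below.

The degree of a rational function in $L^2_+$ is its number of poles. The solitons of \eqref{Szego} are the solutions of degree one. We use two kinds of building blocks. The first one is taken from \cite{GG26}.

\begin{definition}
A solution $R$ of \eqref{Szego} is a traveling quasi--periodic breather of order $n$ and velocity $c$ if $R(t,x)=\mathcal G(t\varpi)(x-ct)$ for some $\varpi\in\R^n$ and some continuous map $\mathcal G:\T^n\to H^{1/2}_+$.
\end{definition}

\begin{definition}
Let $\beta=(a,v)\in\R\times(0,\infty)$ and $x_\beta(t)=a-v/t$. A bubble of type $\beta$ is a family $B(t)$ of rational functions in $L^2_+$, defined for large $|t|$, with bounded degree and bounded $L^\infty$ norm, all of whose poles $\zeta$ satisfy
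\[
|\zeta-x_\beta(t)|\le|t|^{-2+o(1)},\qquad|\Im\zeta|\ge|t|^{-2-o(1)}\qquad(t\to\pm\infty).
\]
\end{definition}

\subsection{Statement of the results}
Let $u_0\in\cX_\infty$. Denote by $\sigma_1^2>\sigma_2^2>\dots$ the distinct positive eigenvalues of $H_{u_0}^2$, by $E_j$ the eigenspaces, by $m_j$ their dimensions, and by $u_j$ the orthogonal projection of $u_0$ onto $E_j$. We shall see that $u_j\ne0$, and that there are exactly $m_j-1$ real numbers $a$ such that $u_j/(x-a)\in E_j$. We attach to $j$ one velocity $c_j$, and one type $(a,v)$ for each of these numbers $a$, by
\begin{equation}\label{cv}
c_j=\frac{\|u_j\|_{L^2}^2}{2\pi},\qquad v=2\pi\Big\|\frac{u_j}{x-a}\Big\|_{L^2}^{-2}.
\end{equation}
Let $J_c$ be the set of those $j$ with velocity $c$. It is finite because $\sum c_j<\infty$. Let $J_\beta$ be the set of those $j$ to which the type $\beta$ is attached. Finally, $\cV_N$ and $\cB_N$ are the finite sets of velocities and of types attached to the indices $j\le N$. Here is the main result; the case $p=2$ covers all of $H^{1/2}_+$.

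\begin{theorem}\label{main}
Let $1\le p\le\infty$ and $u_0\in\cX_p$. There exist rational traveling quasi--periodic breathers $R_c$ of order $|J_c|$ and velocity $c$, and bubbles $B^N_\beta$ of type $\beta$, such that
\begin{equation}\label{resolution}
\lim_{N\to\infty}\ \limsup_{t\to\pm\infty}\Big\|u(t)-\sum_{c\in\cV_N}R_c(t)-\sum_{\beta\in\cB_N}B^N_\beta(t)\Big\|_{\cX_p}=0 .
\end{equation}
If $J_\beta$ is finite, then $B^N_\beta=B_\beta$ does not depend on $N$, it has degree $|J_\beta|$, and the nonzero singular values of $H_{B_\beta(t)}$ tend to $\sigma_j$, $j\in J_\beta$. If $J_\beta=\{j\}$, one can take a modulated soliton
\begin{equation}\label{modsol}
B_\beta(t,x)=\frac{2\sigma_j\kappa(t)\mathrm e^{i\alpha(t)}}{x-y(t)+i\kappa(t)},\quad
\kappa(t)=|t|^{-2+o(1)},\quad \Big|y(t)-a+\frac vt\Big|\le|t|^{-2+o(1)} .
\end{equation}
\end{theorem}

When all $m_j$ equal one there is no bubble, and the $R_c$ are the breathers of \cite{GG26}. In general we have the following consequences.

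\begin{corollary}\label{cor}
Let $u_0\in H^{1/2}_+$ and $r_N(t)=u(t)-\sum_{c\in\cV_N}R_c(t)$.
\begin{enumerate}
\item For $0\le s<\frac12$, $\lim_N\limsup_{t\to\pm\infty}\|r_N(t)\|_{H^s}=0$, whereas
\[
\lim_{N\to\infty}\lim_{t\to\pm\infty}\|r_N(t)\|^2_{\dot H^{1/2}}=2\pi\sum_j(m_j-1)\sigma_j^2 .
\]
\item Assume that $m_j\ge2$ for some $j$. Then $u$ has no resolution in $H^{1/2}$ into traveling quasi--periodic breathers. If $u_0\in H^s_+$ with $s>\frac12$, then $\|u(t)\|_{H^s}\ge|t|^{2s-1-o(1)}$. If moreover $u_0\in\cX_1$, then $\liminf_{t\to\pm\infty}|t|^{1-2s}\|u(t)\|_{H^s}>0$.
\end{enumerate}
\end{corollary}

For trace class Hankel operators, no modulation is needed.

\begin{theorem}\label{rigid}
Let $u_0\in\cX_1$, and let $\beta=(a,v)$ be such that $J_\beta$ is finite. Then in \eqref{resolution} one can take
\begin{equation}\label{rigidlaw}
B_\beta(t,x)=\widetilde R_\beta\big(t,\,t^2(x-a)+2vt\big),
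\end{equation}
where $\widetilde R_\beta$ is a rational traveling quasi--periodic breather of order $|J_\beta|$ and velocity $v$, given explicitly in \eqref{tildedata}.

If $u_0=\Pi f$ with $f$ in the Schwartz class, in particular if $u_0$ is rational, then $u_0\in\cX_1$ and all the sets $J_\beta$ are finite. For such data, \eqref{resolution} holds in $H^{1/2}\cap L^\infty$ with the bubbles \eqref{rigidlaw}.
\end{theorem}

Our last result shows that the modulation in Theorem \ref{main} is necessary, and that the exponent $\frac12$ is the threshold for the resolution.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item There exists $u_0\in H^{1/2}_+$ with $m_1=2$ and $m_j=1$ for $j\ge2$, whose only bubble \eqref{modsol} satisfies $\limsup_{t\to+\infty}t^2\kappa(t)=\infty$.
\item There exists $u_0\in L^\infty\cap\bigcap_{s<1/2}H^s_+$ with the following property. For every finite Blaschke product $\Theta=\prod_k\frac{x-z_k}{x-\bar z_k}$ with $z_k\in\C_+$ and $\sum_k\Im z_k=1$, there are $t_n\to+\infty$ and $A_n\in\R$ such that
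\[
\mathrm e^{it_n}u(t_n,\cdot+A_n)\longrightarrow1-\Theta\quad\text{in }L^2 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The solution in (2) is asymptotic to the single soliton $2i/(x+i)$ along one sequence of times. Taking $n$ distant zeros with $\Im z_k=1/n$, we see that at other times it is close to a sum of $n$ solitons of mass $4\pi/n$, for every $n$. Hence $\liminf_{t\to+\infty}\sup_y\int_y^{y+1}|u(t)|^2dx=0$. This rules out any resolution into traveling breathers and bubbles, even in $L^2$.
\end{remark}

\begin{remark}
Outside the cases covered by \eqref{modsol} and \eqref{rigidlaw}, several eigenvalues share the same type $\beta$. We then locate the poles of the bubble and find their scale, but we do not determine their relative positions.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:explicit} extends the explicit formula to the eigenfunctions of a compact Hankel operator. Section \ref{sec:prelim} introduces the spectral data and collects estimates on Hankel operators. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec:main}. As in \cite{GG26}, the breathers are found by reading the explicit formula in moving frames. For the bubbles, the difficulty is that infinitely many small waves may cross the point of concentration, where their sum need not be bounded. We control them by resolvent estimates in $L^r$ which are uniform in time, and we recover rational functions by the Adamyan--Arov--Krein theorem. Theorems \ref{rigid} and \ref{sharp} are proved in Sections \ref{sec:rigid} and \ref{sec:sharp}. The use of the trace norm to reach uniform convergence has a precedent in \cite{TT26}, for half--wave maps with simple spectrum.

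\section{Explicit formula}\label{sec:explicit}

Let $X^*$ be the operator on $L^2_+$ with domain $\mathcal D=\{f:\hat f\in H^1(0,\infty)\}$, defined by $\widehat{X^*f}=i\hat f'$, and let $I_+(f)=\hat f(0^+)$. This operator has no real eigenvalue. For $f,h\in\mathcal D$,
\begin{equation}\label{green}
X^*f=xf+\frac{I_+(f)}{2i\pi},\qquad\la X^*f,h\ra-\la f,X^*h\ra=-\frac i{2\pi}I_+(f)\overline{I_+(h)} .
\end{equation}
For $f\in L^2_+$ and $z\in\C_+$ we have $f(z)=\frac1{2i\pi}I_+((X^*-z)^{-1}f)=\la f,k_z\ra$, where $k_z(x)=\frac1{2i\pi(\bar z-x)}$.

Fix $u_0\in\cX_\infty$, write $H=H_{u_0}$, and set
\begin{gather*}
L(t)=\frac1{2\pi}\int_0^t\la\,\cdot\,,\mathrm e^{-i\tau H^2}u_0\ra\,\mathrm e^{-i\tau H^2}u_0\,d\tau,\qquad\mathcal A(t)=X^*+L(t),\\
\Omega_tf(z)=\frac1{2i\pi}I_+\big((\mathcal A(t)-z)^{-1}f\big),\qquad z\in\C_+ .
\end{gather*}
The resolvent exists and has norm at most $1/\Im z$, because $L(t)$ is bounded and self--adjoint. By definition,
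\begin{equation}\label{inter}
\Omega_t(\mathcal A(t)f)(z)=z\,\Omega_tf(z)+\frac{I_+(f)}{2i\pi},\qquad f\in\mathcal D .
\end{equation}

\begin{theorem}[\cite{GP24}; {\cite[Corollary 2.3]{GG26}}]\label{GP}
For every $t$, the flow map of \eqref{Szego} extends to a continuous norm preserving map of $L^2_+$, and $u(t)=\Omega_t\mathrm e^{-itH^2}u_0$. If $u_0\in H^s_+$ with $s>\frac12$, then $\Omega_t=U(t)\mathrm e^{itH^2/2}$, where $U(t)$ is unitary and $H_{u(t)}U(t)=U(t)H$.
\end{theorem}

The extended flow is a group, by density. We need the following complement.

\begin{proposition}\label{Omega}
If $u_0\in\cX_\infty$, then $\Omega_t$ is a contraction of $L^2_+$,
\[
H_{u(t)}=\Omega_t\mathrm e^{-itH^2}H\Omega_t^*,
\]
and $\Omega_t$ maps $E_j$ unitarily onto $\ker(H_{u(t)}^2-\sigma_j^2)$ for every $j$.
\end{proposition}

\begin{proof}
If $u_0$ is smooth, Theorem \ref{GP} and the antilinearity of $H$ give
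\begin{equation}\label{adj}
\Omega_t^*H_{u(t)}=\mathrm e^{-itH^2}H\Omega_t^* .
\end{equation}
In general, let $u^n_0=u_0(\cdot+i/n)$. Then $H_{u_0^n}=\mathrm e^{-D/n}H\mathrm e^{-D/n}$ with $D=-i\partial_x$, and this tends to $H$ in norm since $H$ is compact. Hence $L^n(t)\to L(t)$ in norm. The resolvent identity gives
\[
\Omega_tf(z)=\la f-L(t)(\mathcal A(t)-z)^{-1}f,k_z\ra,
\]
so $(\Omega^n_t)^*k_z$ converges strongly for each $z$. The $k_z$ span a dense subspace. Therefore the unitary operators $(\Omega_t^n)^*$ converge strongly to an isometry, whose adjoint is $\Omega_t$. Since $u^n(t)\to u(t)$ in $L^2$, we can pass to the limit in \eqref{adj} on $L^2_+\cap L^\infty$. This yields the formula for $H_{u(t)}$, which is thus compact, and $\Omega_t^*H_{u(t)}^2=H^2\Omega_t^*$. So $\Omega_t^*$ maps $\ker(H_{u(t)}^2-\sigma_j^2)$ isometrically into $E_j$. Exchanging the roles of $u_0$ and $u(t)$, we see that the two spaces have the same dimension.
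\end{proof}

\section{Preliminary results}\label{sec:prelim}

\subsection{Spectral data}
The next two propositions are close to known statements. For the inclusion $E_j\subset\mathcal D$ and the fact that $u_j\neq0$ when $u_0\in H^{1/2}_+$, see \cite[Section 3]{GG26}. For the rational case, see \cite{Poc11b} and \cite{GP22}. We give proofs in the generality and with the normalization needed here.

By \emph{data} $\bd$ we mean the following. There is a set of \emph{principal} indices, denoted by $j,k$. Each of them carries numbers $\lambda_j\in\C\setminus\{0\}$, $g_j>0$, $\gamma_j\in\R$, the moduli $\sigma_j=|\lambda_j|$ being distinct. Each $j$ also carries a finite, possibly empty, set $\Lambda_j$ of \emph{secondary} indices, denoted by $\ell,m$, with numbers $b_\ell>0$ and pairwise distinct numbers $a_\ell\in\R$. The letter $e$ stands for an index of either kind. For $\ell\in\Lambda_j$ we set $\lambda_\ell=\lambda_j$ and $g_\ell=0$. The matrix $M=M(\bd)$ is defined by
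\begin{equation}\label{M}
\begin{gathered}
M_{jj}=\gamma_j-\frac{ig_j^2}{4\pi},\qquad M_{jk}=\frac{ig_jg_k}{2\pi}\,\frac{\sigma_j^2-\lambda_j\bar\lambda_k}{\sigma_k^2-\sigma_j^2}\quad(j\ne k),\\
M_{\ell\ell}=a_\ell,\qquad M_{j\ell}=M_{\ell j}=b_\ell\quad(\ell\in\Lambda_j),
\end{gathered}
\end{equation}
all other entries being zero. We put $c_j=\sigma_j^2g_j^2/2\pi$. The data $\bd(t)$ are obtained from $\bd$ by replacing $\lambda_j$ and $\gamma_j$ with
\[
\lambda_j(t)=\lambda_j\mathrm e^{-it\sigma_j^2},\qquad\gamma_j+c_jt .
\]

\begin{proposition}\label{basis}
Let $u_0\in\cX_\infty$. There are data $\bd$ and an orthonormal family $(\varphi_e)$ in $\mathcal D$ such that $\varphi_j$ and $(\varphi_\ell)_{\ell\in\Lambda_j}$ form a basis of $E_j$, and
\[
H\varphi_e=\lambda_e\varphi_e,\quad I_+(\varphi_e)=g_e,\quad u_0=\sum_j\lambda_jg_j\varphi_j,\quad\mathcal A(t)\varphi_e=\sum_{e'}M(\bd(t))_{e'e}\,\varphi_{e'} .
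\]
\end{proposition}

\begin{proof}
We have $\widehat{Hf}(\xi)=\frac1{2\pi}\int_\xi^\infty\hat u_0(\eta)\overline{\hat f(\eta-\xi)}\,d\eta$. Letting $\xi\to0$, we get $I_+(Hf)=\la u_0,f\ra$ for all $f\in L^2_+$. In particular $u_0\perp\ker H$, so $u_0=\sum u_j$. Differentiating in $\xi$, we get $H\mathcal D\subset\mathcal D$ and
\begin{equation}\label{XH}
X^*Hf=HX^*f-\frac i{2\pi}\overline{I_+(f)}\,u_0,\qquad f\in\mathcal D .
\end{equation}
Thus $H$ is compact on $\mathcal D$ for the graph norm, and $\sigma_k^2-H^2$ has index zero on $\mathcal D$. Its range is annihilated by the forms $\la\cdot,h\ra$, $h\in E_k$, which span a space of dimension $m_k$ since $\mathcal D$ is dense. So its kernel in $\mathcal D$ has dimension at least $m_k$, which means $E_k\subset\mathcal D$. Using \eqref{XH} twice,
\begin{equation}\label{comm}
(\sigma_k^2-H^2)X^*f=\frac i{2\pi}\big(I_+(f)Hu_0-\la f,u_0\ra u_0\big),\qquad f\in E_k .
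\end{equation}

If $u_k=0$, then $I_+$ vanishes on $HE_k=E_k$. By \eqref{comm} and \eqref{green}, $X^*$ is then a symmetric operator on $E_k$ and has a real eigenvalue, which is impossible. So $u_k\ne0$. Projecting \eqref{comm} onto $E_k$ gives $I_+(f)Hu_k=\la f,u_k\ra u_k$. Hence $Hu_k\in\C u_k$, and the kernel of $I_+$ in $E_k$ is $F_k=E_k\cap u_k^\perp$. Let $\varphi_k$ be the unit vector of $\C u_k$ with $g_k:=I_+(\varphi_k)>0$. Then $H\varphi_k=\lambda_k\varphi_k$ with $|\lambda_k|=\sigma_k$, and $\la u_0,\varphi_k\ra=I_+(H\varphi_k)=\lambda_kg_k$.

By \eqref{comm}, $X^*F_k\subset E_k$. By \eqref{green}, the compression of $X^*$ to $F_k$ is self--adjoint. Let $(\varphi_\ell)_{\ell\in\Lambda_k}$ be an orthonormal basis of eigenvectors of this compression, so that
\begin{equation}\label{second}
(X^*-a_\ell)\varphi_\ell=(x-a_\ell)\varphi_\ell=b_\ell\varphi_k .
\end{equation}
Since $X^*$ has no real eigenvalue, the $b_\ell$ are nonzero and the $a_\ell$ are distinct. We fix the phase of $\varphi_\ell$ by $b_\ell>0$. By \eqref{XH}, $(X^*-a_\ell)H\varphi_\ell=b_\ell\lambda_k\varphi_k$, whence $H\varphi_\ell=\lambda_k\varphi_\ell$.

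The components of $X^*\varphi_k$ in $E_k$ are given by \eqref{green}, with $\gamma_k=\Re\la X^*\varphi_k,\varphi_k\ra$. The others are given by \eqref{comm}, since $Hu_0=\sum\sigma_j^2g_j\varphi_j$. This proves the last formula at $t=0$. Finally,
\[
L(t)\varphi_\ell=0,\qquad L(t)\varphi_k=\sum_j\frac{g_jg_k}{2\pi}\int_0^t\lambda_j(\tau)\overline{\lambda_k(\tau)}\,d\tau\ \varphi_j,
\]
and computing the integrals gives the formula for all $t$.
\end{proof}

If $u_k/(x-a)\in E_k$ with $a$ real, then this function lies in $F_k$ by \eqref{green}, and $a$ is one of the $a_\ell$. So the velocities in \eqref{cv} are the numbers $c_k$ above, and the types attached to $k$ are the pairs $(a_\ell,b_\ell^2/c_k)$, $\ell\in\Lambda_k$. We denote by $\Lambda^\beta$ the set of all secondary indices of type $\beta$. It has exactly one element in each $\Lambda_k$ with $k\in J_\beta$.

For finite data $\bd$, let $g$ be the column $(g_e)$. We define a row $w=(w_e)=w[\bd]$ and a function $G[\bd]$ by
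\begin{equation}\label{model}
w(z)\,(M-z)=\frac{g^T}{2i\pi},\qquad G[\bd]=\sum_j\lambda_jg_jw_j .
\end{equation}
By \eqref{green} and Proposition \ref{basis}, every rational $u_0$ is equal to $G[\bd]$ for its own data, and $\varphi_e=w_e$. Here is the converse.

\begin{proposition}\label{finite}
Let $\bd$ be finite data. The eigenvalues of $M$ lie in the open lower half plane, the $w_e$ are orthonormal in $L^2_+$, and
\[
H_{G[\bd]}f=\sum_e\lambda_e\la w_e,f\ra w_e .
\]
The solution of \eqref{Szego} with datum $G[\bd]$ is $G[\bd(t)]$, and for this datum $\Omega_tw_e[\bd]=w_e[\bd(t)]$.
\end{proposition}

\begin{proof}
Let $S=\operatorname{diag}(\lambda_e)$. One checks on \eqref{M} that
\begin{equation}\label{alg}
M-M^*=-\frac i{2\pi}gg^T,\qquad MS=SM^T .
\end{equation}
So the eigenvalues have nonpositive imaginary part. Suppose $M\theta=x\theta$ with $x$ real. Then $g^T\theta=0$ and $M^*\theta=x\theta$, hence $MS\bar\theta=xS\bar\theta$. Thus $\ker(M-x)$ is invariant under $\theta\mapsto S\bar\theta$, and under its square $\operatorname{diag}(|\lambda_e|^2)$. If this kernel is nontrivial, it contains some $\theta\ne0$ supported in one block $\{j\}\cup\Lambda_j$. Then $\theta_j=0$, $(a_\ell-x)\theta_\ell=0$ and $\sum b_\ell\theta_\ell=0$, which forces $\theta=0$.

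It follows that $w_e\in L^2_+$ and $\hat w(\xi)=g^T\mathrm e^{-i\xi M}$ for $\xi>0$. By \eqref{alg},
\[
\frac d{d\xi}|\mathrm e^{-i\xi M}\theta|^2=-\frac1{2\pi}|\hat w(\xi)\theta|^2,
\]
and integration in $\xi$ shows that the $w_e$ are orthonormal. Again by \eqref{alg},
\[
\widehat{G[\bd]}(\xi+\eta)=g^T\mathrm e^{-i\xi M}S\,\mathrm e^{-i\eta M^T}g=\sum_e\lambda_e\hat w_e(\xi)\hat w_e(\eta),
\]
which is the formula for the Hankel operator. Moreover $I_+(w_e)=g_e$, and $M$ is the matrix of $X^*$ in the basis $(w_e)$. So $G[\bd]$ has data $\bd$, and the last assertions follow from Theorem \ref{GP} and Proposition \ref{basis}.
\end{proof}

\begin{remark}\label{breathers}
Suppose that $\bd$ has $n$ principal indices, no secondary index, and that all $c_j$ are equal to $c$. Then $w[\bd(t)](\cdot+ct)$ depends on $t$ only through the phases of the $\lambda_j(t)$, and it is a continuous function of these phases with values in $H^{1/2}_+$. So it stays in a compact set, and $G[\bd(t)]$ is a traveling quasi--periodic breather of order $n$ and velocity $c$.
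\end{remark}

\subsection{Estimates on Hankel operators}
Let $\tau_1(T)\ge\tau_2(T)\ge\dots$ be the singular values of a compact operator $T$, repeated with multiplicity. We use three classical facts; see \cite[Chapters 1 and 4]{Pel03}. First, by Kronecker's theorem, the rank of $H_h$ is the degree of $h$. Second, by Nehari's theorem, $H_h$ has a bounded symbol of norm $\|H_h\|$. With the theorems of M. Riesz and of John--Nirenberg, this gives
\begin{equation}\label{Lr}
\|H_hf\|_{L^r}\le C_r\|H_h\|\,\|f\|_{L^r},\quad\|h\|_{L^r}\le C_r(\|h\|_{L^2}+\|H_h\|),\quad2\le r<\infty .
\end{equation}
Third, by the Adamyan--Arov--Krein theorem \cite{AAK71}, for $h\in\cX_\infty$ and $n\ge1$ there is a rational $h_n\in L^2_+$ of degree at most $n$ with $\|H_{h-h_n}\|=\tau_{n+1}(H_h)$. Since also $\tau_{n+i}(H_{h-h_n})\le\tau_i(H_h)$, we get
\begin{equation}\label{AAK}
\|H_{h-h_n}\|_{\fS_p}\le\delta_n(H_h),\qquad\delta_n(T):=(2n)^{1/p}\tau_{n+1}(T)+\|(\tau_i(T))_{i>n}\|_{\ell^p}.
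\end{equation}
The function $\delta_n$ is continuous on $\fS_p$, and $\delta_n(T)\to0$ as $n\to\infty$ for every $T\in\fS_p$.

Let $\mathcal H^\infty$ be the space of bounded holomorphic functions on $\C_+$. For $h\in L^2_+$ and $f\in\mathcal H^\infty$ we still write $H_hf=\Pi(h\bar f)$, so that $H_h1=h$. For $z\in\C_+$ we set $N_z(h)^2=\int_0^\infty|h(z+i\eta)|^2d\eta$. By Hilbert's inequality, $N_z(h)^2\le\frac12\|h\|_{L^2}^2$.

\begin{lemma}\label{vertical}
Assume that $H_h=\sum_n\alpha_n\la f_n,\cdot\ra f'_n$, with unit vectors $f_n,f_n'\in L^2_+$ and $\sum|\alpha_n|<\infty$. Then, for $f\in\mathcal H^\infty$ and $z\in\C_+$,
\[
|H_hf(z)|\le\sqrt2\,\pi\|f\|_{L^\infty}\sum_n|\alpha_n|N_z(f_n') .
\]
In particular $\|H_hf\|_{L^\infty}\le\pi\|H_h\|_{\fS_1}\|f\|_{L^\infty}$ and $\|h\|_{L^\infty}\le\pi\|H_h\|_{\fS_1}$.
\end{lemma}

\begin{proof}
Differentiating the Cauchy integral, we get
\[
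(H_hf)'(z)=2i\pi\la H_h(fk_z),k_z\ra=2i\pi\sum_n\alpha_n\,\Pi(f_n\bar f)(z)\,f_n'(z).
\]
Integrate from $z$ to $z+i\infty$, and use the Cauchy--Schwarz inequality together with $N_z(\Pi(f_n\bar f))\le\|f\|_{L^\infty}/\sqrt2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

Let $u_0\in\cX_p$ have data $\bd$. All limits in $t$ are taken as $t\to\pm\infty$, and constants may depend on the indices under consideration. Set
\[
q_e(t)=\Omega_t\varphi_e,\qquad T_e(t)f=\lambda_e(t)\la q_e(t),f\ra q_e(t),\qquad M(t)=M(\bd(t)).
\]
By Propositions \ref{Omega} and \ref{basis}, the $q_e(t)$ are orthonormal and
\begin{equation}\label{expansion}
u(t)=\sum_j\lambda_j(t)g_jq_j(t),\qquad H_{u(t)}=\sum_eT_e(t).
\end{equation}
Applying \eqref{inter} to $\varphi_\ell$ and to $\varphi_k$, we obtain the linear system
\begin{gather}
(z-a_\ell)q_\ell=b_\ell q_k\qquad(\ell\in\Lambda_k),\label{sys1}\\
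\Big(c_kt+\gamma_k-\frac{ig_k^2}{4\pi}-z+\sum_{\ell\in\Lambda_k}\frac{b_\ell^2}{z-a_\ell}\Big)q_k+\rho_k=\frac{g_k}{2i\pi},\qquad\rho_k:=\sum_{j\ne k}M_{jk}(t)q_j .\label{sys2}
\end{gather}
It holds in $\C_+$, and almost everywhere on $\R$. Note that
\begin{equation}\label{ell2}
|M_{jk}(t)|\le\frac{g_k\,\sigma_jg_j}{2\pi|\sigma_j-\sigma_k|}\le C_k\,\sigma_jg_j\quad(j\ne k),\qquad\sum_j\sigma_j^2g_j^2=\|u_0\|_{L^2}^2 .
\end{equation}

\subsection{The traveling breathers}
For a velocity $c$, let $\bd_c=(\lambda_j,g_j,\gamma_j)_{j\in J_c}$, with no secondary index, and let
\[
R_c(t)=G[\bd_c(t)].
\]
This is a traveling quasi--periodic breather by Remark \ref{breathers}. The following lemma adapts the moving frame argument of \cite[Section 4.1]{GG26}.

\begin{lemma}\label{travel}
For $k\in J_c$, $\|q_k(t)-w_k[\bd_c(t)]\|_{L^2}\to0$.
\end{lemma}

\begin{proof}
Fix $z\in\C_+$ and evaluate \eqref{sys2} at $z+ct$. By Bessel's inequality, the sequence $(q_j(t,z+ct))_j$ is bounded in $\ell^2$. By \eqref{ell2}, each $\rho_k(t,z+ct)$ is therefore bounded. For $k\notin J_c$, the coefficient of $q_k$ is $(c_k-c)t+O(1)$, so $q_k(t,z+ct)\to0$. Using \eqref{ell2} again, we infer that $\sum_{j\notin J_c}M_{jk}(t)q_j(t,z+ct)\to0$ for $k\in J_c$. Hence the row $(q_k(t,z+ct))_{k\in J_c}$ solves the system \eqref{model} for the data $\bd_c(t)$ at the point $z+ct$, up to an error $o(1)$. The inverse of the matrix of this system has norm at most $1/\Im z$. Consequently $(q_k(t)-w_k[\bd_c(t)])(\cdot+ct)$ tends to $0$ pointwise in $\C_+$, hence weakly in $L^2_+$. Both terms have norm one, and the second stays in a compact set. So the convergence is strong.
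\end{proof}

By \eqref{expansion} and Proposition \ref{finite}, it follows that
\begin{equation}\label{Rc}
\Big\|R_c(t)-\sum_{j\in J_c}\lambda_j(t)g_jq_j(t)\Big\|_{L^2}+\Big\|H_{R_c(t)}-\sum_{j\in J_c}T_j(t)\Big\|_{\fS_1}\longrightarrow0 .
\end{equation}

\subsection{Uniform bounds in $L^r$}
Call an exponent $r$ \emph{admissible} if $2\le r<\infty$, or if $r=\infty$ and $u_0\in\cX_1$. The set $\Sigma=\{0\}\cup\{\sigma_j^2\}$ is the spectrum of $H_{u(t)}^2$ for all $t$.

\begin{lemma}\label{uniform}
Let $r$ be admissible and let $\Phi$ be holomorphic near $\Sigma$. Then
\[
\|\Phi(H_{u(t)}^2)f\|_{L^r}\le C\|f\|_{L^r},\qquad t\in\R,\quad f\in L^2_+\cap L^r .
\]
Moreover, $q_k(t)$ and $\rho_k(t)$ are bounded in $L^r$ uniformly in $t$, for every principal index $k$.
\end{lemma}

\begin{proof}
In this proof, bounds are uniform in $t$ and we write $u=u(t)$. By the Cauchy formula, it suffices to bound $(\mu-H_u^2)^{-1}$ for $\mu$ in a compact set disjoint from $\Sigma$. On this set, $|\mu|\ge2\delta$ for some $\delta>0$.

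Let $h$ be the approximant of degree at most $n$ of $u$ given by \eqref{AAK}, and let $K=H_{u-h}^2$. The singular values of $H_u$ do not depend on $t$. By \eqref{Lr}, or by Lemma \ref{vertical} if $r=\infty$, we can thus fix $n$ so that $K$ has norm at most $\delta$ both for the $L^2$ norm and for the $L^r$ norm. Then $(\mu-K)^{-1}$ is bounded for both norms, and so is
\[
F=(\mu-K)^{-1}(H_u^2-K).
\]
The rank of $F$ is at most $2n$. The operator $(1-F)^{-1}=(\mu-H_u^2)^{-1}(\mu-K)$ is bounded on $L^2_+$, by self--adjointness of $H_u^2$. Hence the eigenvalues of $F$ are bounded and stay away from $1$. The Cayley--Hamilton theorem on the range of $F$ gives a monic polynomial $P$ of degree at most $2n+1$ with $P(F)=0$, whose coefficients are bounded and for which $|P(1)|$ is bounded below. Then
\[
(1-F)^{-1}=\frac{Q(F)}{P(1)},\qquad Q(\nu)=\frac{P(1)-P(\nu)}{1-\nu},
\]
is bounded for the $L^r$ norm. So is $(\mu-H_u^2)^{-1}=(1-F)^{-1}(\mu-K)^{-1}$.

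Next, $u$ and $H_uu=\sum\sigma_j^2g_jq_j$ are bounded in $L^r$, by \eqref{Lr} or Lemma \ref{vertical}. The function $\lambda_k(t)g_kq_k$ is the spectral projection of $u$ for the isolated eigenvalue $\sigma_k^2$, so it is bounded in $L^r$. Finally, by \eqref{M},
\begin{equation}\label{rho}
\rho_k=\frac{ig_k}{2\pi}\,\Phi_k(H_u^2)\big(H_uu-\overline{\lambda_k(t)}\,u\big),
\end{equation}
where $\Phi_k(\mu)=0$ near $\sigma_k^2$ and $\Phi_k(\mu)=(\sigma_k^2-\mu)^{-1}$ near the rest of $\Sigma$.
\end{proof}

\subsection{Concentration of the secondary eigenfunctions}
Let $\ell\in\Lambda_k$ have type $\beta=(a,v)$, so that $b_\ell^2=vc_k$. Using \eqref{sys1}, we rewrite \eqref{sys2} as
\begin{equation}\label{key}
\frac{b_\ell t}v\,(z-x_\beta(t))\,q_\ell+\Big(\nu_\ell(z)-\frac{ig_k^2}{4\pi}\Big)q_k+\rho_k=\frac{g_k}{2i\pi},
\end{equation}
where $\nu_\ell(z)=\gamma_k-z+\sum_{m\in\Lambda_k\setminus\{\ell\}}b_m^2/(z-a_m)$ is holomorphic near $a$.

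\begin{lemma}\label{conc}
There is a function $\omega=\omega(t)\to\infty$, with $\omega=|t|^{o(1)}$, such that for every $\beta$ and every $\ell\in\Lambda^\beta$,
\begin{equation}\label{concentration}
\int_{|x-x_\beta(t)|\ge\omega t^{-2}}|q_\ell(t)|^2dx+\sup_{|I|=\omega^{-1}t^{-2}}\int_I|q_\ell(t)|^2dx\longrightarrow0,
\end{equation}
the supremum being taken over intervals. If $u_0\in\cX_1$, this holds for every function $\omega\to\infty$.
\end{lemma}

\begin{proof}
Let $U$ be a compact interval centered at $a$ on which $\nu_\ell$ is bounded. By Lemma \ref{travel}, the mass of $q_k(t)$ escapes to infinity. So \eqref{sys1} gives $\|q_\ell(t)\|_{L^2(\R\setminus U)}\to0$. For admissible $r$, \eqref{key} and Lemma \ref{uniform} give
\[
\|(x-x_\beta(t))q_\ell(t)\|_{L^r(U)}\le C_r/|t| .
\]
By H\"older's inequality, for any $\omega\ge1$,
\begin{equation}\label{outer}
\|q_\ell(t)\|_{L^2(|x-x_\beta(t)|\ge\omega t^{-2})}\le C_r\,\omega^{-\frac12-\frac1r}|t|^{\frac2r}+o(1).
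\end{equation}
In particular the mass of $q_\ell(t)$ outside $U_t=\{|x-x_\beta(t)|\le v/(2|t|)\}$ tends to $0$. On $U_t$ we have $|q_\ell|\le C|t||q_k|$ by \eqref{sys1}. So, if $|I|=\omega^{-1}t^{-2}$,
\begin{equation}\label{inner}
\|q_\ell(t)\|_{L^2(I)}\le C_r\,\omega^{-\frac12+\frac1r}|t|^{\frac2r}+o(1).
\end{equation}
If $u_0\in\cX_1$, we take $r=\infty$. In general, choosing $r$ large proves \eqref{concentration} for $\omega=|t|^\e$, for each $\e>0$. A diagonal argument in $\e$ and $\ell$ completes the proof.
\end{proof}

Define the intervals
\[
I_j(t)=\{|x-c_jt|\le|t|^{1/2}\},\qquad I_\ell(t)=\{|x-x_\beta(t)|\le|t|^{-3/2}\}\quad(\ell\in\Lambda^\beta).
\]
By Lemmas \ref{travel} and \ref{conc}, the mass of $q_e(t)$ outside $I_e(t)$ tends to $0$, for every index $e$. If $e\notin\Lambda^\beta$, then for large $|t|$ the distance $d_e(t)$ from $x_\beta(t)$ to $I_e(t)$ satisfies
\begin{equation}\label{sep}
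d_e(t)\ge C^{-1}|t|^{-1},\qquad|I_e(t)|/d_e(t)\to0 .
\end{equation}

\subsection{The bubbles}
Set $T^\beta(t)=\sum_{\ell\in\Lambda^\beta}T_\ell(t)$. Its nonzero singular values are the $\sigma_j$, $j\in J_\beta$, so $\delta_n(T^\beta)$ does not depend on $t$.

\begin{proposition}\label{bubble}
For every $n\ge1$ there is a bubble $B$ of type $\beta$ and of degree at most $n$ such that
\[
\limsup_{t\to\pm\infty}\|H_{B(t)}-T^\beta(t)\|_{\fS_p}\le\delta_n(T^\beta).
\]
If $J_\beta$ is finite, there is a bubble $B_\beta$ of degree $|J_\beta|$ with $\|H_{B_\beta(t)}-T^\beta(t)\|_{\fS_1}\to0$. If in addition $u_0\in\cX_1$, the points $t^2(\zeta-x_\beta(t))$, where $\zeta$ is a pole of $B_\beta(t)$, stay in a compact subset of the open lower half plane.
\end{proposition}

\begin{proof}
We first show that $T^\beta(t)$ is asymptotic to a Hankel operator. Let
\[
\chi_t(x)=\frac{i|t|^{-5/4}}{x-x_\beta(t)+i|t|^{-5/4}},\qquad h(t)=\Pi(\bar\chi_tu(t)).
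\]
Since $\chi_t\in\mathcal H^\infty$,
\[
H_{h(t)}f=H_{u(t)}(\chi_tf)=\sum_e\lambda_e(t)\la\bar\chi_tq_e,f\ra q_e .
\]
We have $|\chi_t|\le1$. On $I_e(t)$, $\chi_t$ tends uniformly to $1$ if $e\in\Lambda^\beta$, and to $0$ otherwise, by \eqref{sep}. So each term of the series differs by $o(1)$ from $T_e(t)$ or from $0$, according to the case. The tails of the series are small in $\fS_p$, uniformly in $t$. Hence $\|H_{h(t)}-T^\beta(t)\|_{\fS_p}\to0$. By \eqref{AAK}, there are rational functions $h_n(t)$ of degree at most $n$ with
\begin{equation}\label{hn}
\limsup\|H_{h_n(t)}-T^\beta(t)\|_{\fS_p}\le\delta_n(T^\beta).
\end{equation}

Next we remove the misplaced poles. Let $\omega$ be as in Lemma \ref{conc}. Call a pole $\zeta$ of $h_n(t)$ \emph{bad} if
\[
|\Im\zeta|<\omega^{-2}t^{-2}\qquad\text{or}\qquad|\zeta-x_\beta(t)|>\omega^2t^{-2},
\]
and put $\Theta_\zeta(x)=(x-\bar\zeta)/(x-\zeta)$. In the first case, $|\Theta_\zeta-1|\le4/\omega$ outside an interval of length $\omega^{-1}t^{-2}$. In the second case, since $|\Theta_\zeta'(x)|\le2/|x-\zeta|$, we have $|\Theta_\zeta(x)-\Theta_\zeta(x_\beta(t))|\le4/\omega$ for $|x-x_\beta(t)|\le\omega t^{-2}$. Let $\Theta$ be the product of the $\Theta_\zeta$ over the bad poles, counted with multiplicity, times a suitable unimodular constant. By \eqref{concentration},
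\[
\|(\Theta-1)q_\ell(t)\|_{L^2}\to0\qquad\text{for all }\ell\in\Lambda^\beta,
\]
and therefore $T^\beta(t)\Theta-T^\beta(t)\to0$ in $\fS_p$.

Set $B(t)=\Pi(\bar\Theta h_n(t))$. This is a rational function whose poles are among the poles of $h_n(t)$ which are not bad. Since $H_{B(t)}=H_{h_n(t)}\Theta$, it also satisfies \eqref{hn}. It is bounded in $L^\infty$ by Lemma \ref{vertical}, because $H_{B(t)}$ has bounded norm and bounded rank. So $B$ is the required bubble.

If $n=|J_\beta|<\infty$, then $\delta_n(T^\beta)=0$. The ranks being at most $n$, both $H_{h_n(t)}-T^\beta(t)$ and $H_{B(t)}-T^\beta(t)$ tend to $0$ in $\fS_1$. Thus $B(t)$ has degree $n$ for large $|t|$, so $h_n(t)$ has no bad pole. We take $B_\beta=h_n$. This function does not depend on $\omega$. When $u_0\in\cX_1$, $\omega$ may tend to infinity arbitrarily slowly, and the last assertion follows.
\end{proof}

\subsection{Strong convergence}
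Every bubble $B$ tends to $0$ in $L^2$. Indeed, if $\Theta=\prod\Theta_\zeta$ is the product over all its poles, then $B=H_B(1-\Theta)$, and
\[
\|1-\Theta\|_{L^2}\le\sum_\zeta(4\pi|\Im\zeta|)^{1/2}\to0 .
\]
Fix $N$. For $\beta\in\cB_N$, let $B^N_\beta=B_\beta$ if $J_\beta$ is finite. Otherwise, let $B^N_\beta$ be given by Proposition \ref{bubble}, with $n$ so large that $\delta_n(T^\beta)\le1/(N|\cB_N|)$. The indices $e$ which belong neither to some $J_c$, $c\in\cV_N$, nor to some $\Lambda^\beta$, $\beta\in\cB_N$, all satisfy $|\lambda_e|<\sigma_N$. By \eqref{expansion} and \eqref{Rc}, the upper limit in \eqref{resolution} is at most
\[
\Big(\sum_{j>N}\|u_j\|_{L^2}^2\Big)^{1/2}+\big\|(\lambda_e)_{|\lambda_e|<\sigma_N}\big\|_{\ell^p}+\frac1N,
\]
which tends to $0$ as $N\to\infty$.

For finite $J_\beta$, the convergence of the singular values follows from Proposition \ref{bubble}. If $J_\beta=\{j\}$, then $B_\beta=A/(x-y+i\kappa)$, whose singular value is $|A|/2\kappa$. Multiplying by $1+o(1)$ gives \eqref{modsol}. Theorem \ref{main} is proved.

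\subsection{Proof of Corollary \ref{cor}}
By \eqref{expansion}, \eqref{Rc} and \eqref{HS},
\[
\|r_N(t)\|_{L^2}^2\to\sum_{c_j\notin\cV_N}\|u_j\|_{L^2}^2,\qquad\frac{\|r_N(t)\|_{\dot H^{1/2}}^2}{2\pi}\to\sum_j(m_j-1)\sigma_j^2+\sum_{c_j\notin\cV_N}\sigma_j^2 .
\]
Assertion (1) follows by interpolation.

For (2), let $\ell\in\Lambda_j$ and $K=t^2/\omega^2$. By \eqref{concentration}, $q_\ell(t)$ is, up to $o(1)$ in $L^2$, a function of $L^1$ norm at most $(2\omega t^{-2})^{1/2}$. Hence $\|\hat q_\ell(t)\|_{L^2(0,K)}\to0$. Split $u(t)=u^<+u^>$ at frequency $K$. The function $H_{u^<}q_\ell$ involves only the restriction of $\hat q_\ell$ to $(0,K)$, and $\|H_{u^<}\|$ is bounded by \eqref{HS}. So $H_{u^<}q_\ell\to0$, and
\[
\sigma_j=\|H_{u(t)}q_\ell\|_{L^2}\le(2\pi)^{-1/2}\|u^>\|_{\dot H^{1/2}}+o(1).
\]
For a finite sum of traveling quasi--periodic breathers, the $H^{1/2}$ norm of the part at frequencies above $K$ tends to $0$, by compactness. So there is no resolution into such breathers. Moreover $\|u^>\|_{\dot H^{1/2}}\le K^{1/2-s}\|u(t)\|_{H^s}$, whence $\|u(t)\|_{H^s}\ge C^{-1}(|t|/\omega)^{2s-1}$ for large $|t|$. When $u_0\in\cX_1$, the function $\omega\to\infty$ is arbitrary, and this gives the last assertion.

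\section{Proof of Theorem \ref{rigid}}\label{sec:rigid}

Assume that $u_0\in\cX_1$ and that $J=J_\beta$ is finite. We use the notation
\[
f^\sharp(y)=f\big(x_\beta(t)+y/t^2\big).
\]
The map $f\mapsto t^{-1}f^\sharp$ is unitary on $L^2_+$, and $(H_hf)^\sharp=H_{h^\sharp}f^\sharp$.

\subsection{The other waves do not act on the bubble}

\begin{lemma}\label{background}
For $k\in J$ and $y\in\C_+$, $\ \sum_{j\notin J}M_{jk}(t)\,q_j(t)^\sharp(y)\to0$.
\end{lemma}

\begin{proof}
Write $u=u(t)$ and $B=B_\beta(t)$, and let $z=x_\beta(t)+y/t^2$. For $e\notin\Lambda^\beta$ we have $q_e=\Pi(\mathbf 1_{I_e}q_e)+o(1)$ in $L^2$. Estimating the Cauchy integral and using \eqref{sep}, we get
\[
N_z(q_e)\le C\big(|I_e(t)|/d_e(t)\big)^{1/2}+o(1)\to0 .
\]
Now $H_{u-B}=\sum_{e\notin\Lambda^\beta}T_e+o(1)$ in $\fS_1$, and $\sum|\lambda_e|<\infty$. By Lemma \ref{vertical} and dominated convergence, for every bounded family $f=f(t)$ in $\mathcal H^\infty$,
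\begin{equation}\label{uB}
(H_uf)^\sharp(y)-H_{B^\sharp}f^\sharp(y)\longrightarrow0 .
\end{equation}

Let $P(\mu)=\prod_{j\in J}(\mu-\sigma_j^2)$. We claim that, for every such family,
\begin{equation}\label{kill}
\big(P(H_u^2)H_uf\big)^\sharp(y)\longrightarrow0 .
\end{equation}
It suffices to prove this along a subsequence of any sequence of times tending to $\pm\infty$. The functions $B^\sharp$ are rational of degree $|J|$ and bounded in $L^\infty$, and their poles stay in a compact subset of the lower half plane. So we may assume that $B^\sharp\to B_\infty$ in $L^2\cap L^\infty$, and that $f^\sharp\to f_\infty$ weakly-$*$ in $L^\infty$. The nonzero singular values of $H_{B_\infty}$ are the $\sigma_j$, $j\in J$. By \eqref{uB}, $(H_uf)^\sharp\to H_{B_\infty}f_\infty$ pointwise in $\C_+$. By Lemma \ref{vertical}, $H_uf$ is again bounded in $\mathcal H^\infty$, so this convergence is also weak-$*$, and the argument can be iterated. The left side of \eqref{kill} therefore tends to $P(H_{B_\infty}^2)H_{B_\infty}f_\infty(y)$. Approximating $f_\infty$ by $f_\infty/(1-i\e x)$, we see that $H_{B_\infty}f_\infty$ belongs to the finite dimensional space $H_{B_\infty}L^2_+$. On this space $P(H_{B_\infty}^2)$ vanishes, and \eqref{kill} follows.

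As in \eqref{rho},
\[
\sum_{j\notin J}M_{jk}(t)q_j=\frac{ig_k}{2\pi}\,\Phi(H_u^2)\big(H_uu-\overline{\lambda_k(t)}\,u\big),
\]
where $\Phi=0$ near each $\sigma_j^2$, $j\in J$, and $\Phi(\mu)=(\sigma_k^2-\mu)^{-1}$ near the rest of $\Sigma$. Write $\Phi=P\Psi$ and $\Psi(\mu)=\Psi(0)+\mu\Psi_1(\mu)$. The functions $\Psi,\Psi_1$ are holomorphic near $\Sigma$ and real on $\Sigma$, so
\[
\Psi(H_u^2)H_uu=H_u\big(\Psi(H_u^2)u\big),\qquad\Psi(H_u^2)u=H_u\big(\Psi(0)+\Psi_1(H_u^2)H_uu\big).
\]
By Lemma \ref{uniform} with $r=\infty$, our sum thus has the form $P(H_u^2)H_uf$ with $f$ bounded in $\mathcal H^\infty$. We conclude by \eqref{kill}.
\end{proof}

\subsection{The concentrating breather}
For $k\in J$, let $\ell=\ell(k)$ be the element of $\Lambda_k\cap\Lambda^\beta$. Define data $\tilde\bd=(\lambda_k,\tilde g_k,\tilde\gamma_k)_{k\in J}$, with no secondary index, by
\begin{equation}\label{tildedata}
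\tilde g_k=\frac v{b_\ell}\,g_k,\qquad\tilde\gamma_k=\frac{v^2}{b_\ell^2}\,\nu_\ell(a),\qquad\text{and set}\quad\widetilde R_\beta(t)=G[\tilde\bd(t)] .
\end{equation}
We have $\sigma_k^2\tilde g_k^2/2\pi=c_kv^2/b_\ell^2=v$ for all $k\in J$. By Remark \ref{breathers}, $\widetilde R_\beta$ is a traveling quasi--periodic breather of velocity $v$.

Let $Q_k=-t^{-1}q_{\ell(k)}^\sharp$. This is a unit vector of $L^2_+$, so $Q_k(y)$ is bounded for fixed $y\in\C_+$. By \eqref{sys1}, $q_k^\sharp(y)=\frac{v-y/t}{b_\ell}Q_k(y)$. Evaluate \eqref{key} at $z=x_\beta(t)+y/t^2$, multiply by $v/b_\ell$, and use Lemma \ref{background}. We obtain
\[
\Big(\tilde\gamma_k-\frac{i\tilde g_k^2}{4\pi}-y\Big)Q_k(y)+\sum_{j\in J\setminus\{k\}}M(\tilde\bd(t))_{jk}\,Q_j(y)=\frac{\tilde g_k}{2i\pi}+o(1).
\]
Up to $o(1)$, this is the system \eqref{model} for $\tilde\bd(t)$ at the point $y+vt$. As in Lemma \ref{travel}, it follows that
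\[
\|Q_k-w_k[\tilde\bd(t)](\cdot+vt)\|_{L^2}\to0 .
\]
The function $B$ on the right side of \eqref{rigidlaw} satisfies $B^\sharp=\widetilde R_\beta(t,\cdot+vt)$. It is therefore a bubble of type $\beta$, and $\|H_B-T^\beta(t)\|_{\fS_1}\to0$ by Proposition \ref{finite}. So it can replace $B_\beta$ in \eqref{resolution}.

\subsection{Smooth decaying data}
Let $u_0=\Pi f$ with $f$ in the Schwartz class. On the Fourier side, $H$ has the smooth and rapidly decreasing kernel $\frac1{2\pi}\hat f(\xi+\eta)$, so it is trace class. From $H\varphi_j=\lambda_j\varphi_j$ we get
\[
\|\hat\varphi_j'\|_{L^2(0,\infty)}+\|\xi^3\hat\varphi_j\|_{L^2(0,\infty)}\le C/\sigma_j,
\]
with $C$ independent of $j$. By interpolation, $g_j^2\le C/\sigma_j$ and $\|\partial_x\varphi_j\|_{L^2}^2\le C\sigma_j^{-2/3}$. In particular $c_j\le C\sigma_j$. If $j\in J_\beta$, then \eqref{second} shows that $\varphi_j(a)=0$, and Hardy's inequality gives
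\[
1=vc_j\Big\|\frac{\varphi_j}{x-a}\Big\|_{L^2}^2\le4vc_j\|\partial_x\varphi_j\|_{L^2}^2\le Cv\,\sigma_j^{1/3}.
\]
Hence $J_\beta$ is finite. The $\cX_1$ norm controls the $H^{1/2}$ norm and, by Lemma \ref{vertical}, the $L^\infty$ norm. Theorem \ref{rigid} is proved.

\section{Proof of Theorem \ref{sharp}}\label{sec:sharp}

Both examples are limits of rational functions. At each step we add a structure which is far away at time $0$, or which the main soliton only reaches at a late time.

\subsection{A bubble which deviates from the exact law}
Let $\bd^0$ have one principal index, with $\lambda_1=1$, $g_1=\sqrt{2\pi}$, $\gamma_1=0$, and one secondary index $\ell$, with $a_\ell=0$, $b_\ell=1$. Then $c_1=1$ and $x_\beta(t)=-1/t$. We construct finite data $\bd^n$ by adding principal indices only, and we set $u_0^n=G[\bd^n]$.

Given $\bd^{n-1}$ and $\e_n>0$, define a rational function $h$ by
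\[
\hat h(\xi)=\frac{4\pi n}K\sum_{i=1}^K2^{-i}\mathrm e^{-2^{-i}\xi},\qquad\xi>0 .
\]
Then $\hat h\ge0$, $h(0)=2n$, and $\|h\|_{H^{1/2}}^2\le Cn^2/K$. The nonzero singular values of $H_h$ are the eigenvalues of a multiple of the Cauchy matrix $\big(2^{-(i+i')/2}/(2^{-i}+2^{-i'})\big)$. This matrix is totally positive, so they are simple \cite{GK02}. We use the norm $\|f\|_*^2=\|f\|_{L^2}^2+\|f\|_{\dot H^{1/2}}^2$. Choose $K$ so large that $\|h\|_*<\e_n$, and that $\|H_h\|$ is less than $\frac12$ and less than all the $\sigma_j$ of $\bd^{n-1}$. Let $\bh$ be the data of $h$, and set
\[
\bd^n=\bd^{n-1}\cup\bh(-t_n),
\]
where $t_n$ is a large odd multiple of $\pi$.

As $t_n\to\infty$, the new diagonal entries of $M(\bd^n)$ tend to infinity and all other entries remain bounded. By the Schur complement formula, $u_0^n\to u_0^{n-1}$ pointwise in $\C_+$. Moreover $\|u^n_0\|_*^2=\|u_0^{n-1}\|_*^2+\|h\|_*^2$, by Proposition \ref{finite} and \eqref{HS}. So the convergence is weak in $H^{1/2}$, and $\|u_0^n-u_0^{n-1}\|_*\to\|h\|_*<\e_n$.

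Now consider $M=M(\bd^n(t_n))$, and let $Y$ be the set of principal indices other than $1$. For real $x\ne0$, define a column $\theta$ by
\[
\theta_1=1,\qquad\theta_\ell=1/x,\qquad\theta_Y=-(M_{YY}-x)^{-1}M_{Y1}.
\]
The inverse exists by Proposition \ref{finite}. All the entries of $(M-x)\theta$ vanish except the one of index $1$, which we call $d$. By \eqref{alg}, $\Im d=-|g^T\theta|^2/4\pi$. By \eqref{model}, $q_1(t_n,x)\,d=g^T\theta/2i\pi$. Hence
\begin{equation}\label{q1}
|q_1(t_n,x)|\le2/|g^T\theta|\qquad\text{whenever }g^T\theta\ne0 .
\end{equation}
Let $t_n\to\infty$ and $x\to0$. The diagonal entries of $M_{YY}$ coming from $\bd^{n-1}$ tend to infinity, the remaining block is $M(\bh)$, and $\lambda_1(t_n)=-1$. By \eqref{M} and \eqref{model}, summing over the indices of $\bh$,
\[
\frac{g^T\theta}{g_1}\longrightarrow1+\sum_j\frac{g_j(\sigma_j^2+\lambda_j)}{1-\sigma_j^2}\,w_j[\bh](0)=1+\big[(1-H_h^2)^{-1}(H_hh+h)\big](0).
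\]
All the terms of the Neumann series have nonnegative Fourier transforms, so this limit is at least $1+h(0)>2n$. We can therefore fix $t_n\ge4n$ so large that $\|u_0^n-u_0^{n-1}\|_*<\e_n$ and that, by \eqref{q1} and \eqref{sys1},
\begin{equation}\label{flat}
|q_\ell(t_n,x)|=\frac{|q_1(t_n,x)|}{|x|}\le\frac{t_n}n\qquad\text{for }\Big|x+\frac1{t_n}\Big|\le\frac1{2t_n}.
\end{equation}

If $\sum\e_n<\infty$, then $u_0^n$ converges in $H^{1/2}$ to some $u_0$. Since $H_{u_0^n}\to H_{u_0}$ in norm, $u_0$ has $m_1=2$ and $m_j=1$ for $j\ge2$. Passing to the limit in \eqref{second} shows that its bubble has type $(0,1)$. The function $q_\ell(t)$ spans $\ker(H_{u(t)}^2-1)\cap u(t)^\perp$, and the flow is continuous on $H^{1/2}_+$. So we can choose the $\e_n$ inductively so small that, for each $n$, the functions $q_\ell(t_n)$ associated with $u_0$ and with $u_0^n$ differ by at most $1/n$ in $L^2$, up to a phase. By \eqref{flat}, for the datum $u_0$, the mass of $q_\ell(t_n)$ on the interval of length $nt_n^{-2}$ centered at $y(t_n)$ is then $O(1/n)$.

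On the other hand, $H_{B_\beta(t)}-T_\ell(t)\to0$. Hence $|q_\ell(t)|^2$ is asymptotic in $L^1$ to $\kappa/\big(\pi((x-y)^2+\kappa^2)\big)$. This forces $t_n^2\kappa(t_n)\to\infty$, which proves (1).

\subsection{Failure of the resolution below $H^{1/2}$}
Consider finite data with a single principal index, with $\lambda_1=1$, $g_1^2=4\pi$ and $\gamma_1=0$. By Proposition \ref{finite}, the corresponding solution is
\begin{equation}\label{herglotz}
u(t,z)=\frac{2i\,\mathrm e^{-it}}{F(z)-2t+i},\qquad F(z)=z+\sum_\ell\frac{b_\ell^2}{a_\ell-z}.
\end{equation}
It satisfies $|u|\le2$ and $\|u(t)\|_{L^2}^2=4\pi$, and its $H^{1/2}$ norm is bounded in terms of the number of indices $\ell$.

Let $\Theta$ be a Blaschke product as in the statement. Then $\|1-\Theta\|_{L^2}^2=4\pi$. The function $F_\Theta=i(1+\Theta)/(1-\Theta)$ is rational, real on $\R$, maps $\C_+$ into $\C_+$, and equals $z+O(1)$ at infinity. Therefore
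\[
1-\Theta=\frac{2i}{F_\Theta+i},\qquad F_\Theta(z)=z-y_\Theta+K_\Theta(z),
\]
where $y_\Theta\in\R$ and $K_\Theta$ is a finite sum of terms $b^2/(a-z)$ with $a$ real. By separability, there is a sequence $(\Theta_n)$ of such products for which every $1-\Theta$ is a limit point of $(1-\Theta_n)$ in $L^2$. Set
\[
F_0(z)=z,\qquad F_n(z)=F_{n-1}(z)+K_{\Theta_n}(z-A_n),\qquad t_n=\tfrac12(A_n+y_{\Theta_n}),
\]
and let $u^n$ be the solution \eqref{herglotz} with $F=F_n$. As $A_n\to+\infty$, pointwise in $\C_+$,
\[
u^n(0)\to u^{n-1}(0),\qquad\mathrm e^{it_n}u^n(t_n,\cdot+A_n)\to1-\Theta_n .
\]
All these functions have the same $L^2$ norm, so both limits hold in $L^2$. The first one also holds in $H^s$ for every $s<\frac12$, since $u^n(0)$ stays bounded in $H^{1/2}$. By the continuity of the flow on $L^2_+$, we can fix $A_n$ so large that $t_n\ge n$ and that the quantities
\begin{gather*}
\|u^n(0)-u^{n-1}(0)\|_{H^{\frac12-\frac1{2n}}},\qquad\max_{i<n}\|u^n(t_i)-u^{n-1}(t_i)\|_{L^2},\\
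\|\mathrm e^{it_n}u^n(t_n,\cdot+A_n)-(1-\Theta_n)\|_{L^2}
\end{gather*}
are all at most $2^{-n}$. Then $u^n(0)$ converges in every $H^s$, $s<\frac12$, to some $u_0$ with $|u_0|\le2$. The solution with this datum satisfies
\[
\|\mathrm e^{it_n}u(t_n,\cdot+A_n)-(1-\Theta_n)\|_{L^2}\le2^{1-n}.
\]
This proves (2).

\end{document}
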